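\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bT}{\mathbf T}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bN}{\mathbf N}\newcommand{\bR}{\mathbf R}
\newcommand{\fr}{\mathfrak}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Res}{Res}

\begin{document}
\baselineskip=15.5pt

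\title[Cohomological representations are automorphic]{Every cohomological representation of a complex or real semisimple Lie group is automorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex simple Lie group. We show that all irreducible unitary representations of $G$ with non-zero relative Lie algebra cohomology occur in $L^2(\Gamma\backslash G)$ for a single arithmetic uniform lattice $\Gamma$, which may be of any of the three types considered by Paul. This determines the degrees in which a compact locally symmetric space of type IV can have cohomology not represented by invariant forms. We then prove that every cohomological representation of any connected semisimple Lie group with finite centre, with any coefficients, is automorphic for a uniform lattice. The proofs use the twisted trace formula for a quadratic extension. In it a certain Eisenstein term has a higher power of $2$ in its denominator than every term that could cancel it.
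\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite centre, $K$ a maximal compact subgroup, and $X=G/K$. If $\Gamma$ is a uniform lattice in $G$, then $L^2(\Gamma\backslash G)$ is a Hilbert sum of irreducible unitary representations $\pi$ with finite multiplicities $m(\pi,\Gamma)$. We call $\pi$ \emph{automorphic} if $m(\pi,\Gamma)>0$ for some such $\Gamma$. For torsion-free $\Gamma$, Matsushima's formula \cite{matsushima} reads
\begin{equation}\label{mats}
H^k(\Gamma\backslash X;\C)\cong\bigoplus_{\pi}m(\pi,\Gamma)\,H^k(\fr g,K;\pi).
\end{equation}
An irreducible unitary $\pi$ is \emph{cohomological} if $H^*(\fr g,K;\pi\otimes V)\ne0$ for some finite dimensional representation $V$. By Vogan and Zuckerman \cite{vz}, these are the modules $A_{\fr q}(\lambda)$. To know what cohomology the compact quotients of $X$ can have, one must know which of them are automorphic.

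Discrete series are automorphic by DeGeorge and Wallach \cite{dw}. For classical groups, Li \cite{li} obtained large families by theta lifting, and Arthur's classification \cite{arthurbook} gives another approach (see \cite{bmm}). The method of Burger, Li and Sarnak \cite{burger} also reaches exceptional groups, but it needs the representation to be isolated. No non-trivial cohomological representation of a complex simple group is isolated in the unitary dual (see \cite{bergeron}). Lefschetz numbers were used by Rohlfs and Speh \cite{rohlfsspeh} and by Borel, Labesse and Schwermer \cite{bls}. Geometric cycles were used by Millson and Raghunathan \cite{mira}, Schimpf \cite{schimpf}, Mondal and Sankaran \cite{ms}, and Paul \cite{paul}, whose paper is our starting point.

Suppose that $G$ is complex and simple, with set of simple roots $\Phi$. Its cohomological representations for trivial coefficients are indexed by the subsets $\Phi'\subset\Phi$ \cite{enright}. As in \cite{paul}, $A_{\Phi'}$ denotes the one attached to the standard parabolic subalgebra $\fr l\oplus\fr n$ whose Levi factor has simple roots $\Phi\setminus\Phi'$. Thus $A_\emptyset$ is trivial. The cohomology of $A_{\Phi'}$ has Poincar\'e polynomial
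\begin{equation}\label{poincare}
P(\Phi',t)=t^{\dim\fr n}(1+t)^{|\Phi'|}\prod_j(1+t^{2d_j+1}),
\end{equation}
where the $d_j$ are the exponents of $[\fr l,\fr l]$.

Paul considers arithmetic uniform lattices of three types, recalled in \S\ref{forms}. When $G$ is not of type $B_n$, \cite[Th.~1.1]{paul} gives classes not represented by invariant forms in a list of degrees. From these, \cite[Th.~1.2]{paul} deduces the automorphy of one specified $A_{\Phi'}$ in type $D_n$ $(n>4)$, of at least one out of three in type $C_n$ $(n\ge6)$, and of at least one out of two in type $F_4$. We obtain all the representations and all possible degrees, for every $G$.

\begin{theorem}\label{th1}
Let $G$ be a connected complex simple Lie group. Let $\Gamma_0$ be a uniform lattice in $G$ of type $1$, of type $2$, or of type $3$ attached to an inner involution. Then $\Gamma_0$ has a torsion-free subgroup $\Gamma$ of finite index with the following properties.

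(i) $m(A_{\Phi'},\Gamma)>0$ for every $\Phi'\subset\Phi$.

(ii) $H^k(\Gamma\backslash X;\C)$ contains a class not represented by a $G$-invariant form if and only if $t^k$ occurs in $P(\Phi',t)$ for some non-empty $\Phi'\subset\Phi$.
\end{theorem}

The proof is given in \S\ref{pf1}. By \eqref{mats}, no uniform lattice has such a class in any other degree. The lowest degree in (ii) is $n$ for $A_n$, $2n-1$ for $B_n$ and $C_n$, $2n-2$ for $D_n$ $(n\ge4)$, and $16,27,57,15,5$ for $E_6,E_7,E_8,F_4,G_2$. For $F_4$ we get all degrees from $15$ to $37$ except $17$ and $35$, while \cite{paul} gives $16,24,28,36$.

The method is not limited to complex groups or to trivial coefficients.

\begin{theorem}\label{th2}
Let $G$ be a connected semisimple Lie group with finite centre. There is an arithmetic uniform lattice $\Gamma_0$ in $G$ such that every cohomological representation of $G$ occurs in $L^2(\Gamma\backslash G)$ for some subgroup $\Gamma$ of finite index in $\Gamma_0$.
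\end{theorem}

The proof is given in \S\ref{pf2}. The idea for both theorems is as follows. Our lattices come from groups over a number field $F$ for which $\fr q$ becomes rational over $E=F(i)$. A Hecke character of the Levi factor then gives an Eisenstein series over $E$. It enters the discrete part of the twisted trace formula for $E/F$ with coefficient $\pm2^{-r}$, where $r$ is the split rank of the centre of the Levi factor. For a general group we cannot exclude other terms with the same Hecke eigenvalues. We show instead that they come from larger Levi subgroups, and we choose test functions whose traces are algebraic integers. The other terms then have denominator at most $2^{r-1}$, so the total is not zero.

That Eisenstein terms descend to discrete automorphic forms is the mechanism of automorphic induction in Langlands \cite{langlands} and Arthur and Clozel \cite{ac}. Automorphic induction was applied to cohomology by Labesse and Schwermer \cite{ls} and by Clozel \cite{clozel87}. The comparison in \S\ref{comparison} is a simple case of the stabilisations of Kottwitz \cite{kottwitzell} and Labesse \cite{labesse99}. To our knowledge, the argument of \S\ref{eisenstein} which excludes cancellation is new. We use neither a classification of automorphic representations nor the weighted fundamental lemma.

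\section{Arithmetic uniform lattices and cohomological representations}

\subsection{Rational forms}\label{forms}
We use Borel's construction \cite{borel}. Let $\fr s$ be a complex simple Lie algebra of rank $l$, with Cartan subalgebra $\fr h$, simple roots $\Phi$ and Chevalley basis $\{H_\psi,E_\alpha\}$. The $\Q$-span $\fr u$ of the vectors $iH_\psi$, $E_\alpha-E_{-\alpha}$, $i(E_\alpha+E_{-\alpha})$ is a rational structure on a compact real form. Let $\sigma$ be an automorphism of $\fr s$ with $\sigma^2=1$ and
\[
\sigma(E_{\pm\psi})=\epsilon_\psi E_{\pm\sigma(\psi)},\qquad \epsilon_\psi\in\{1,-1\}\quad(\psi\in\Phi),
\]
where $\psi\mapsto\sigma(\psi)$ is an automorphism of the Dynkin diagram. Every involution of $\fr s$ is conjugate to such a $\sigma$, and $\sigma$ is inner exactly when it fixes $\Phi$ pointwise \cite[\S4.1]{paul}. It preserves $\fr u$; let $\fr u^\pm$ be its eigenspaces there.

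Let $F\subset\C$ be a number field, and let $v_0$ be the place given by the inclusion. We assume that $F$ has other infinite places and that they are all real. We call them the \emph{compact places}, and fix one of them, $v_1$. Let $d\in F$ be positive at the compact places. If $v_0$ is real, assume that $d<0$ at $v_0$ and that $\sigma\ne1$. Let $\bG$ be the simply connected $F$-group with Lie algebra
\[
\fr m=F\fr u^+\oplus\sqrt d\,F\fr u^- ,
\]
and let $\bT$ be the maximal torus with Lie algebra $\fr m\cap\fr h$. Put $G_v=\bG(F_v)$.

At a compact place $G_v$ is compact. Hence congruence subgroups of $\bG(F)$ are uniform lattices in $G_{v_0}$. If $v_0$ is real, $G_{v_0}$ is the real form with Cartan involution $\sigma$. If $v_0$ is complex, $G_{v_0}$ is the complex group with Lie algebra $\fr s$.

Up to isogeny and commensurability, the lattices of \cite[\S3.2, \S4.4]{paul} arise in this way with $v_0$ complex. Type $2$ is the case $\sigma=1$. Type $1$ is the case where $\sigma=1$ and $F$ is a quadratic extension of a totally real field. Type $3$ is the case where $\sigma$ is an involution.

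\subsection{Cohomological representations}\label{cohom}
Let $E=F(i)$, and let $\tau$ generate $\mathrm{Gal}(E/F)$. Let $Z\in\sum\Q H_\psi$ be fixed by $\sigma$. Then $iZ\in\fr m$, so $Z\in\fr m\otimes_FE$ and $\tau Z=-Z$. The roots with $\alpha(Z)\ge0$ therefore define a parabolic $E$-subgroup $\bQ=\bL\bN$ which is opposite to $\tau\bQ$. Its Levi factor $\bL$, the centraliser of $Z$, is defined over $F$.

Taking $Z$ regular shows that $\bT$ lies in a Borel subgroup defined over $E$. The torus $\bT$ splits over $E(\sqrt d)$, and the Galois group over $E$ permutes the simple coroots. So $\bT_E$ is a product of copies of $\mathbb G_m$ and $\Res_{E(\sqrt d)/E}\mathbb G_m$.

Let $\nu$ be the determinant of the action of $\bL$ on the Lie algebra $\fr n$ of $\bN$. Let $\lambda$ be a $\sigma$-invariant algebraic character of $\bL$ with $\langle\lambda,\alpha\rangle\ge0$ for the roots $\alpha$ in $\fr n$. Both characters are defined over $E$. As $\bL(F_{v_1})$ is compact, $\bL$ has no non-trivial character over $F$, and hence
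\begin{equation}\label{anti}
\nu(\tau x)=\tau(\nu(x))^{-1},\qquad\lambda(\tau x)=\tau(\lambda(x))^{-1}.
\end{equation}
Define a representation of $G_{v_0}$ by
\[
\pi(Z,\lambda)=\begin{cases}
A_{\fr q}(\lambda)&\text{if $v_0$ is real},\\
\Ind_{\bQ(\C)}^{\bG(\C)}\big(\nu\lambda^2/|\nu\lambda^2|\big)&\text{if $v_0$ is complex}.
\end{cases}
\]
Parabolic induction is always normalised. These representations are irreducible and unitary. If $v_0$ is real, they are all the cohomological representations of $G_{v_0}$ \cite{vz}. The same holds if $v_0$ is complex and $\sigma$ fixes $\Phi$ pointwise \cite{enright,vz}. For complex $v_0$ and dominant $Z$ we have $\pi(Z,1)=A_{\Phi'}$, where $\Phi'=\{\psi:\psi(Z)>0\}$.

Both main theorems will follow from the next one.

\begin{theorem}\label{main}
Assume either that $\lambda=1$, or that $F$ has a totally real subfield $F_0$ such that $v_0$ is the only place of $F$ above $v_0|_{F_0}$. Then $\pi(Z,\lambda)$ occurs in $L^2(\Gamma\backslash G_{v_0})$ for some congruence subgroup $\Gamma$ of $\bG(F)$.
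\end{theorem}

\section{Comparison of two trace formulas}\label{comparison}

\subsection{Orbital integrals}
Put $\bG'=\Res_{E/F}\bG$ and $G'_v=\bG(E\otimes_FF_v)$. Let $\A$ be the ring of adeles of $F$. The group $\bG$ acts on itself by conjugation, and $\bG'$ acts on itself by $\delta\mapsto x^{-1}\delta\tau(x)$. Let $c:\bG\to\fr C$ be the map onto the variety of semisimple classes, and put $c'(\delta)=c(\delta\tau(\delta))$. The map $c':\bG'\to\fr C$ is defined over $F$.

We call $a\in\fr C$, and the elements of $\bG$ and $\bG'$ above it, \emph{regular} if $a$ is a regular semisimple class. As $\bG$ is simply connected, the centralisers of the elements of this class are tori. Conjugation identifies them with a single torus $T_a$, defined over the field of definition of $a$. Over $\overline F$ we have $\bG'=\bG\times\bG$ and $c'(\delta_1,\delta_2)=c(\delta_1\delta_2)$. So $c^{-1}(a)$ and $c'^{-1}(a)$ are homogeneous spaces under $\bG$ and $\bG'$ with the same stabiliser $T_a$. We use the same measure on $T_a(F_v)$ for both, chosen locally constant in $a$.

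Test functions are smooth and compactly supported. For a test function $h$ on $G_v$ or $G'_v$, let $O_y(h)$ be its integral over the orbit of a regular element $y$. Let $SO_a(h)$ be the sum of $O_y(h)$ over the finitely many orbits above $a\in\fr C(F_v)$. Functions $\phi$ on $G'_v$ and $f$ on $G_v$ are \emph{associated} if $SO_a(\phi)=SO_a(f)$ for all regular $a$. We use three facts.

(T1) If $v$ splits in $E$, then $G'_v=G_v\times G_v$, and $\phi_1\otimes\phi_2$ is associated with $\phi_1*\phi_2$.

(T2) For almost all $v$, the units of the spherical Hecke algebras are associated. This is the fundamental lemma for base change \cite{kottwitzunit,clozel90}.

(T3) The maps $c,c'$ are submersions on the regular sets. So if $h$ has regular support, then $a\mapsto SO_a(h)$ is smooth with compact support. Conversely, every smooth function with compact support in the image of the regular set arises in this way, from an $h$ with regular support for which $O_y(h)$ depends only on the image of $y$. This follows by taking local sections through each orbit and a partition of unity.

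\subsection{The geometric sides}
Let $\bR$ be $\bG$ or $\bG'$. For a test function $h=\bigotimes h_v$ on $\bR(\A)$ put
\[
\mathcal T(h)=\sum_y\vol(T_a(F)\backslash T_a(\A))\prod_vO_y(h_v).
\]
Here $y$ runs over the regular orbits in $\bR(F)$ with anisotropic stabiliser, and $a$ is the image of $y$. Call $h_v$ \emph{stabilising} if $H^1(F_v,\bR)=1$, and $O_y(h_v)$ depends only on $a$ and vanishes unless $T_a$ is anisotropic over $F_v$. The condition on $H^1$ holds at finite places. For $\bG'$ it also holds at real places.

\begin{lemma}\label{stab}
If $h_{v'}$ is stabilising for some place $v'$, then
\[
\mathcal T(h)=\sum_a k_a\prod_vSO_a(h_v).
\]
The sum is over the regular $a\in\fr C(F)$ with $T_a$ anisotropic, and the constants $k_a$ are the same for $\bG$ and $\bG'$.
\end{lemma}

\begin{proof}
The facts on Galois cohomology used here are in \cite[Ch.~6]{pr}. Fix $a$, put $T=T_a$, and let $Y$ be the fibre above $a$. We may assume that $T$ is anisotropic over $F_{v'}$ and that $Y(F_v)\neq\emptyset$ for all $v$. Otherwise $a$ contributes zero to both sides.

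Then $Y$ has a rational point (compare \cite{borovoi}). Indeed, the obstruction to lifting $Y$ to an $\bR$-torsor is a locally trivial class in $H^2(F,T)$. It vanishes because $T$ is anisotropic at one place. The group $H^1(F,T)$ maps onto $\prod_{v\text{ real}}H^1(F_v,T)$, so we can twist the torsor to make it trivial at the real places. It is then trivial, by the Hasse principle for the simply connected group $\bR$.

Fix a rational point. The orbits in $Y(F_v)$ correspond to
\[
\mathcal D_v=\ker\big(H^1(F_v,T)\to H^1(F_v,\bR)\big),
\]
and for almost all $v$ only the base orbit meets the support of $h_v$ \cite{kottwitzell,labesse99}. By the Hasse principle, the rational orbits correspond to the inverse image of $\prod\mathcal D_v$ under
\[
j:H^1(F,T)\to\bigoplus_vH^1(F_v,T).
\]
By Tate--Nakayama duality, $\operatorname{coker}j$ embeds in the group of Galois coinvariants of $X_*(T)$. The group $\mathcal D_{v'}=H^1(F_{v'},T)$ is the whole group of local coinvariants, since $T$ is anisotropic at $v'$. Thus $\mathcal D_{v'}$ maps onto $\operatorname{coker}j$.

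The orbital integrals do not depend on the component in $\mathcal D_{v'}$. So their sum over the adelic orbits with trivial image in $\operatorname{coker}j$ is $|\operatorname{coker}j|^{-1}\prod_vSO_a(h_v)$. The lemma follows, with
\[
k_a=\vol(T(F)\backslash T(\A))\,|\ker j|\,/\,|\operatorname{coker}j|.\qedhere
\]
\end{proof}

\subsection{The compact places}
A $\tau$-stable irreducible representation $\Pi$ of $G'_v$ has two extensions to $G'_v\rtimes\langle\tau\rangle$. Fix one, with $\tau$ fixing the spherical vector in the unramified case, and put $\tr\widetilde\Pi(\phi)=\tr(\Pi(\phi)\Pi(\tau))$.

\begin{lemma}\label{lefschetz}
At a compact place $v$ there is a $K$-finite stabilising function $\phi_v$ on $G'_v$ which is associated with a constant function $f_v$ and has the following property. For $\Pi$ irreducible, unitary and $\tau$-stable, $\tr\widetilde\Pi(\phi_v)$ is $\pm1$ if $\Pi$ is one of the $A_{\Phi'}$, and is $0$ otherwise.
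\end{lemma}

\begin{proof}
Here $G'_v$ is a complex group, $\tau$ is a Cartan involution, and $K=G_v$. Labesse's Lefschetz function $\phi$ is a $K$-finite test function with two properties (see \cite{labesse91} and \cite[App.~A]{labesse99}). First, $\tr\widetilde\Pi(\phi)$ is the alternating trace of $\tau$ on the relative Lie algebra cohomology of $\Pi$. Second, for regular $\delta$ above $a$, $O_\delta(\phi)$ is $\vol(T_a(F_v))^{-1}$ if $T_a(F_v)$ is compact, and $0$ otherwise.

Put $\phi_v=2^{-l}\phi$. The regular $a$ with $T_a(F_v)$ compact are those in $c(G_v)$. Above each of them lie one orbit in $G_v$ and $|H^1(\R,T_a)|=2^l$ orbits in $G'_v$. Hence $\phi_v$ is associated with the constant $\vol(G_v)^{-1}$.

The cohomology of $A_{\Phi'}$ is $\Hom_K(\bigwedge^*\fr p,A_{\Phi'})$. Only the lowest $K$-type contributes to it, and this $K$-type has multiplicity one \cite{vz}. On it $\tau$ acts by a sign, while on $\bigwedge^k\fr p$ it acts by $(-1)^k$. So the alternating trace is $\pm P(\Phi',1)=\pm2^l$, by \eqref{poincare}. Other unitary representations have no cohomology.
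\end{proof}

\subsection{The spectral sides}
For a Levi $E$-subgroup $M$ of $\bG$, let $\fr a_M=\Hom(X^*(M)_E,\R)$, $r(M)=\dim\fr a_M$, and $W(M)=N_{\bG(E)}(M)/M(E)$. Let $\xi$ be an irreducible representation in the discrete spectrum of $L^2(M(E)\exp(\fr a_M)\backslash M(\A_E))$. We write $I(\xi)$ for the representation of $\bG(\A_E)$ induced from the $\xi$-isotypic subspace. It is a Hilbert sum of irreducible representations with finite multiplicities.

\begin{proposition}\label{identity}
Let $\phi=\bigotimes\phi_v$ and $f=\bigotimes f_v$ be associated at every place, $K$-finite at $v_0$, and as in Lemma \ref{lefschetz} at the compact places. Suppose that at two finite places $v_2,v_3$ the function $\phi_v$ is supported on regular elements with $F_v$-anisotropic stabiliser. Suppose also that $f_{v_2}$ is stabilising and has regular support. Then
\begin{equation}\label{tf}
\tr\big(f\mid L^2(\bG(F)\backslash\bG(\A))\big)=\sum_{(M,\xi)}2^{-r(M)}\sum_\Pi n(\xi,\Pi)\prod_v\tr\widetilde\Pi_v(\phi_v).
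\end{equation}
Here $(M,\xi)$ runs over the $\bG(E)$-conjugacy classes of pairs for which $I(\xi)$ has regular infinitesimal character at $v_1$, and $\Pi$ runs over the $\tau$-stable irreducible constituents of $I(\xi)$. The $n(\xi,\Pi)$ are integers independent of $\phi$. If $\tau$ preserves $(M,\xi)$ and acts by $-1$ on $\fr a_M$, and $\Pi$ occurs once in $I(\xi)$, then $n(\xi,\Pi)=\pm1$.
\end{proposition}

\begin{proof}
By the trace formula for a compact quotient, the left side is $\mathcal T(f)$. By Lemma \ref{stab}, applied at $v_2$ for $f$ and at $v_1$ for $\phi$, this equals $\mathcal T(\phi)$.

By the hypothesis at $v_2$ and $v_3$, the simple form of Arthur's invariant twisted trace formula applies. It states that
\begin{equation}\label{arthur}
\mathcal T(\phi)=\sum_M\frac1{|W(M)|}\sum_s\frac{\tr\big(I_M(\phi)\mathcal M(s)\big)}{|\det(s-1\mid\fr a_M)|}.
\end{equation}
See \cite[(4.3) and \S7]{arthur88}, whose hypotheses in the twisted case are removed by \cite{kr,dm}; see also \cite{lw}. In \eqref{arthur}, $M$ runs over conjugacy classes of Levi subgroups and $I_M=\bigoplus_\xi I(\xi)$. The index $s$ runs over the elements of $\bG(E)\tau$ which normalise $M$ and fix no non-zero vector of $\fr a_M$, taken modulo $M(E)$. The operator $\mathcal M(s)$ is the unitary intertwining operator from the theory of Eisenstein series. It carries $I(\xi)$ to $I(s\xi)$, and twists the action of $\bG(\A_E)$ by $\tau$. These operators and those attached to $W(M)$ satisfy $\mathcal M(ss')=\mathcal M(s)\mathcal M(s')$. The operator $I_M(\phi)$ is of trace class \cite{muller}.

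Only those $\xi$ contribute for which $s\xi\cong\xi$ and, by Lemma \ref{lefschetz}, $I(\xi)$ has regular infinitesimal character at $v_1$. By regularity, such a $\xi$ has trivial stabiliser in $W(M)$. Therefore $\xi$ determines $s$, and $s^2=1$. As $s$ has no fixed vector, it acts by $-1$ on $\fr a_M$, and the determinant has absolute value $2^{r(M)}$. The $|W(M)|$ conjugates of $\xi$ contribute equally.

Finally, $\mathcal M(s)^2=1$, so $\mathcal M(s)$ extends $I(\xi)$ to $\bG(\A_E)\rtimes\langle\tau\rangle$. Let $n(\xi,\Pi)$ be the trace of the resulting involution on the multiplicity space of $\Pi$. If no $s$ fixes $\xi$, put $n(\xi,\Pi)=0$. This gives all the assertions.
\end{proof}

\section{An Eisenstein term which cannot be cancelled}\label{eisenstein}

In this section $Z$ and $\lambda$ are fixed and satisfy the hypothesis of Theorem \ref{main}. Put $r=r(\bL)$. For a local or global character $\chi$ of $\bL$, let $I(\chi)$ be the representation induced from $\bQ$.

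\subsection{A representation of a compact open subgroup}
Let $k$ be a completion of $E$ at a finite place, with ring of integers $\mathcal O$ and residue characteristic $p$. Call a compact open subgroup $J\subset\bG(k)$ \emph{decomposed} if $J=J_-J_0J_+$, where the factors are its intersections with $\tau\bN$, $\bL$ and $\bN$.

Let $\chi$ be a unitary character of $\bL(k)$. By Mackey's formula,
\[
\dim\Hom_J\big(\Ind_{J_0J_+}^J\chi,\ \Ind_{J_0J_-}^J\chi\big)=1.
\]
So these two representations have exactly one irreducible constituent $\varrho(J,\chi)$ in common, and it occurs once in each. This construction is known (see \cite{cmo}). The next lemma is in the spirit of the theory of types for principal series \cite{roche}. We need it for all $p$.

\begin{lemma}\label{type}
Fix a decomposed $J$ and a unitary character $\chi_1$ of $\bL(k)$. Let $\chi=\chi_1\cdot(\beta\circ\nu)$, where $\beta$ is a unitary character of $k^\times$ of sufficiently large conductor. Then $\varrho=\varrho(J,\chi)$ occurs exactly once in $I(\chi)$.
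\end{lemma}

\begin{proof}
Put $Q=\bQ(k)$. The functions in $I(\chi)$ supported on $QJ$ form the representation $\Ind_{J_0J_+}^J\chi$, which contains $\varrho$ once. We show that every copy of $\varrho$ lies in this subspace.

Embed $\bG$ in a general linear group, and let $J^m$ be the group of elements congruent to $1$ modulo $p^m$. On the big cell define $\kappa(n_-xn_+)=\nu(x)$. Let $Y$ be a compact set such that $QY$ is the complement of $QJ$. We claim that there is a constant $C$ such that, for all large $m$:

(a) $\kappa(gg')\kappa(g)^{-1}\kappa(g')^{-1}\in1+p^{2m-C}\mathcal O$ for $g,g'\in J^m$;

(b) for each $y\in Y$, the function $q\mapsto\kappa(y^{-1}qy)\nu(q)^{-1}$ on $Q\cap yJ^my^{-1}$ takes every value in $1+p^{m+C}\mathcal O$.

Statement (a) holds because the function in it is analytic and equals $1$ when $g=1$ or $g'=1$. For (b), let $Z_\nu$ be the central element of $\fr l$ dual to $d\nu$ under the Killing form. Its centraliser is $\bL$, and the differential of $\kappa$ at $1$ is $(Z_\nu,\cdot)$. The function in (b) therefore has differential $(\Ad(y)Z_\nu-Z_\nu,\cdot)$ on $\fr q$. If this were zero, then
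\[
\Ad(y)Z_\nu\in Z_\nu+\fr n=\Ad(\bN(k))Z_\nu,
\]
and so $y\in Q$. Thus the differential is non-zero on the compact set $Y$, and (b) follows from Hensel's lemma.

Let $n$ be least such that $\beta$ is trivial on $1+p^n\mathcal O$, and take $m=n-C-1$. For $n$ large, $\beta$ is trivial on $1+p^{2m-C}\mathcal O$ but not on $1+p^{m+C}\mathcal O$. Also $J^m\subset J$, and $\chi_1$ is trivial on the Levi components of all elements of $J^m$ and of $yJ^my^{-1}$ $(y\in Y)$. By (a), $\omega=\beta\circ\kappa$ is a character of $J^m$.

Let $e_\pm\in\varrho$ be non-zero vectors transforming by $\chi$ under $J_0J_\pm$. Then
\[
\langle\varrho(n_-xn_+)e_+,e_-\rangle=\chi(x)\langle e_+,e_-\rangle,
\]
and $\langle e_+,e_-\rangle\neq0$ because $\varrho$ is irreducible. On $J^m$ this matrix coefficient is a non-zero multiple of $\omega$. So $\varrho$ contains an $\omega$-eigenvector, and is generated by it.

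Now let $\Psi\in I(\chi)$ be an $\omega$-eigenvector. For $y\in Y$ and $q\in Q\cap yJ^my^{-1}$ we have
\[
\beta(\nu(q))\Psi(y)=\Psi(qy)=\beta(\kappa(y^{-1}qy))\Psi(y).
\]
By (b), $\Psi(y)=0$. Hence $\Psi$ is supported on $QJ$, and so are its translates under $J$.
\end{proof}

\subsection{The character and the ramified test functions}\label{choice}
Identify each archimedean completion of $E$ with $\C$ by the embedding which fixes $i$. Let $\eta_0$ be a unitary Hecke character of $\Q(i)$ with archimedean component $z/|z|$ and with $\eta_0(x\bar x)=1$. The character of the curve $y^2=x^3-x$, or its inverse, will do.

If $\lambda=1$, put $\eta_1=1$. Otherwise take an automorphic character of the norm one torus of $F_0(i)/F_0$ which is $z\mapsto z$ at the place below $v_0$ and trivial at the other infinite places. It exists because the archimedean points form a compact subgroup of the adelic quotient. Compose it with $x\mapsto x/\tau(x)$ and with the norm from $E$. This gives a Hecke character $\eta_1$ of $E$ with $\eta_1\circ\tau=\eta_1^{-1}$, equal to $z^2/|z|^2$ above $v_0$ and trivial above the compact places.

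We now make three choices, in this order.

1. The torus $\bT$ is anisotropic at $v_1$. By Chebotarev's theorem it is anisotropic at two finite places $v_2,v_3$. Let $S$ consist of all places of $F$ above a finite set of primes. Take it to contain $v_2,v_3$, and to be so large that outside $S$ all the data above are unramified and (T2) holds.

2. For $v\in S$ choose $t_v$ in a compact subgroup of $\bT(F_v)$ with $t_v^2$ regular. Choose a compact open subgroup $J_v\subset G'_v$ which is a product of decomposed subgroups over the places above $v$, is normalised by $\tau$ and $t_v$, and satisfies
\begin{equation}\label{small}
c'(J_vt_v)\subset c(\bT(F_v)_{\rm reg}).
\end{equation}
For instance, take the exponential of a small multiple of a lattice $\tau\fr j_+\oplus\fr j_0\oplus\fr j_+$ stable under $\tau$ and $t_v$. Then \eqref{small} holds because its right side is an open set containing $c'(t_v)=c(t_v^2)$.

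3. Let $\beta_0$ be a ring class character of $\Q(i)$ ramified only at the primes below $S$. Thus $\beta_0$ has finite order and $\beta_0(x\bar x)=1$. Put
\[
\eta=(\eta_0\beta_0)\circ N_{E/\Q(i)},\qquad\chi=(\eta\circ\nu)(\eta_1\circ\lambda).
\]
The conductor of $\beta_0$ can be made arbitrarily large at all these primes, and local norm maps are open. So we may choose $\beta_0$ such that Lemma \ref{type} applies at every place of $E$ above $S$.

Then $\chi$ is a unitary automorphic character of $\bL(\A_E)$, trivial on $\exp(\fr a_\bL)$. By \eqref{anti} it is $\tau$-invariant. Moreover $\tau$ acts by $-1$ on $\fr a_\bL$, as $\bL$ has no non-trivial character over $F$. At each infinite place $I(\chi)_v$ is irreducible, and at the compact places it is one of the $A_{\Phi'}$.

For $v\in S$, Lemma \ref{type} gives an irreducible representation $\varrho_v$ of $J_v$ which occurs once in $I(\chi)_v$. Its definition is symmetric in $J_+$ and $J_-$, so it is stable under $\tau$ and under $t_v$.

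\begin{lemma}\label{integral}
For $v\in S$ there is a function $\phi_v$ supported on $J_vt_v$ with the following property. For every $\tau$-stable irreducible unitary $\Pi$, the number $\tr\widetilde\Pi(\phi_v)$ is a sum of $\dim\Hom_{J_v}(\varrho_v,\Pi)$ roots of unity. This $\phi_v$ is associated with a function $f_v$ with regular support, which is stabilising if $v=v_2$.
\end{lemma}

\begin{proof}
Let $\widetilde J$ be the subgroup of $G'_v\rtimes\langle\tau\rangle$ generated by $J_v$ and $t_v\tau$. The quotient $\widetilde J/J_v$ is finite cyclic, so $\varrho_v$ extends to a representation $\tilde\varrho$ of $\widetilde J$. Put
\[
\phi_v(g)=\vol(J_v)^{-1}\,\overline{\tr\tilde\varrho(g\tau)}\qquad(g\in J_vt_v).
\]
By Schur orthogonality, $\tr\widetilde\Pi(\phi_v)$ is the trace of $t_v\tau$ on $\Hom_{J_v}(\tilde\varrho,\Pi)$. This space is a representation of the finite group $\widetilde J/J_v$, which proves the first assertion. The second follows from \eqref{small} and (T3).
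\end{proof}

\subsection{Terms with the same Hecke eigenvalues}
Call a finite place $u$ of $E$ \emph{good} if it is not above $S$ and $E_u=\Q_p$ for some $p$. The place of $F$ below a good place splits in $E$.

\begin{lemma}\label{hecke}
Let $\vartheta$ be a Hecke character of $E$ whose archimedean components have the form $(z/|z|)^{n_\iota}$ with $n_\iota\in\Z$. If $\vartheta_u$ has finite order at one good place $u$, then all $n_\iota$ are zero.
\end{lemma}

\begin{proof}
Let $x\in E$ generate a positive power of the prime $u$. As $\vartheta(x)=1$, the product $\prod_\iota(\iota x/\overline{\iota x})^{n_\iota}$ is a root of unity; here $\iota$ runs over the embeddings of $E$ fixing $i$. Only one embedding $E\to\overline\Q_p$ induces $u$. So for each complex embedding of $E$ there is a $p$-adic valuation of $\overline\Q$ which is positive on the corresponding conjugate of $x$ and zero on all the others. The conjugates of $x$ are therefore multiplicatively independent.
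\end{proof}

Let $u$ be good, and let $W_u$ be the Weyl group of $\bT$ in $\bG(E_u)$. Regard $\chi_u$ as a character of $\bT(E_u)$. We claim that, for $w\in W_u$,
\begin{equation}\label{generic}
w\chi_u/\chi_u\text{ has finite order}\ \Longrightarrow\ w\text{ lies in the Weyl group of }\bL.
\end{equation}
Indeed, let $\gamma$ be a cocharacter of $\bT$ defined over $E_u$. In additive notation, $(w\chi_u/\chi_u)\circ\gamma$ is the component at $u$ of
\[
\eta^{\langle w\nu-\nu,\gamma\rangle}\,\eta_1^{\langle w\lambda-\lambda,\gamma\rangle}.
\]
Above $v_1$ this Hecke character has exponent $\langle w\nu-\nu,\gamma\rangle$, which must vanish by Lemma \ref{hecke}. As $w\nu-\nu$ is defined over $E_u$, we get $w\nu=\nu$. This proves \eqref{generic}.

Say that an irreducible representation $\Pi$ of $\bG(\A_E)$ is \emph{close to $\chi$} if two conditions hold. It has the same infinitesimal character as $I(\chi)$ at all infinite places. And $\Pi_v$ is the spherical constituent of $I(\chi)_v$ at every finite $v\notin S$ which splits in $E$.

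\begin{proposition}\label{rigid}
Suppose that $I(\xi)$ has a constituent $\Pi$ close to $\chi$, where $\xi$ belongs to the discrete spectrum of $M$. Then either $r(M)<r$, or $(M,\xi)$ is $\bG(E)$-conjugate to $(\bL,\chi)$.
\end{proposition}

\begin{proof}
We may assume that $M\supset\bT$. Let $\bT_0$ be the maximal $E$-split subtorus of $\bT$. Choose a good place $u$, inert in $E(\sqrt d)$ if this field differs from $E$. Then $\bT_0$ remains a maximal split torus over $E_u$, so the elements of $W_u$ have representatives in $\bG(E)$.

\emph{Step 1: after conjugation, $M\supset\bL$.} Fix a Borel $E$-subgroup $B_L\supset\bT$ of $\bL$, with modulus character $\delta_L$, and put $e=\chi_u\delta_L^{-1/2}$. By \eqref{generic}, $e$ has trivial stabiliser in $W_u$. By the exponents along a Borel subgroup $B\supset\bT$ we mean the characters in the normalised Jacquet module. By the geometric lemma, the exponents of $I(\chi)_u$ along $B$ are the $we$ with $wB_Lw^{-1}\subset B$.

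Let $MN_1$ and $MN_2$ be opposite parabolic subgroups, and let $B_M\supset\bT$ be a Borel subgroup of $M$. As $\xi_u$ is unitary, the representations induced from it through $MN_1$ and $MN_2$ are semisimple and isomorphic. So $\Pi_u$ embeds in both. The cuspidal support of $\xi_u$ lies on $\bT$, so $\xi_u$ has an exponent along $B_M$. By Frobenius reciprocity, this is an exponent of $\Pi_u$ along both $B_MN_1$ and $B_MN_2$. It equals $we$ for a unique $w$, and hence
\[
wB_Lw^{-1}\subset B_MN_1\cap B_MN_2=B_M.
\]
Conjugating $(M,\xi)$, we may assume that $w=1$. Then $\bL\subset M$. If $M\neq\bL$, then $r(M)<r$. So assume from now on that $M=\bL$.

\emph{Step 2: $\xi$ is a character.} Both $\xi_u$ and $\chi_u$ have the exponent $e$ along $B_L$. As $e$ is regular, only one irreducible representation has this exponent, so $\xi_u=\chi_u$. The derived group of $\bL_E$ is simply connected and quasi-split. By strong approximation, $\xi$ is trivial on its adelic points. Hence $\xi$ is a character. Put $\epsilon=\xi/\chi$, so that $\epsilon_u=1$.

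\emph{Step 3: $\epsilon$ is trivial at the infinite places.} At such a place $\iota$ we have $\chi_\iota=\nu_\iota/|\nu_\iota|$, where $\nu_\iota$ is $\nu$ or $\nu\lambda^2$. The character $\xi_\iota$ is unitary with real infinitesimal character. So $\xi_\iota=\nu'_\iota/|\nu'_\iota|$ for an algebraic character $\nu'_\iota$ of $\bL_\C$.

In additive notation, $\frac12\nu'_\iota+\rho_L$ and $\frac12\nu_\iota+\rho_L$ are Weyl conjugate, where $\rho_L$ is half the sum of the positive roots of $\bL$. Since $\rho_L$ is orthogonal to both characters, $\|\nu'_\iota\|=\|\nu_\iota\|$. Apply Lemma \ref{hecke} to $\epsilon\circ\gamma$ for the cocharacters $\gamma$ of $\bT_0$. It shows that $\nu'_\iota-\nu_\iota$ vanishes on $\bT_0$. As $\nu_\iota$ is defined over $E$, it is orthogonal to $\nu'_\iota-\nu_\iota$. Therefore $\nu'_\iota=\nu_\iota$. In particular, $\epsilon$ has finite order on $\bT(\A_E)$.

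\emph{Step 4: $\epsilon=1$.} Let $u'$ be any good place. The representations $I(\xi)_{u'}$ and $I(\chi)_{u'}$ have the same cuspidal support. Taking unitary parts gives $\epsilon_{u'}\chi_{u'}=w\chi_{u'}$ on $\bT(E_{u'})$ for some $w\in W_{u'}$. By \eqref{generic}, $w$ fixes $\chi_{u'}$, so $\epsilon_{u'}=1$ on $\bT(E_{u'})$. By the description of $\bT_E$ in \S\ref{cohom} and Chebotarev's theorem, $\epsilon$ is trivial on $\bT(\A_E)$. At every place the local points of $\bL$ are generated by those of $\bT$ and by unipotent elements. Hence $\epsilon=1$.
\end{proof}

\subsection{The identity at $v_0$}
For an irreducible representation $\pi$ of $G_{v_0}$, let $\mu(\pi)$ be its infinitesimal character. Let $\Pi$ be a $\tau$-stable irreducible representation of $G'_{v_0}$. If $v_0$ is complex, then $\Pi=\pi\otimes\pi$, and we put $\mu(\Pi)=\mu(\pi)$. If $v_0$ is real, let $\mu(\Pi)$ be the holomorphic part of the infinitesimal character of $\Pi$. In both cases $\mu(\Pi)$ determines the infinitesimal character of $\Pi$. Put
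\[
\pi_0=\pi(Z,\lambda),\qquad\Pi_0=I(\chi)_{v_0},\qquad\Lambda=\mu(\pi_0)=\mu(\Pi_0).
\]

A \emph{multiplier} is a function $\alpha(\mu)$ which is the Fourier--Laplace transform of a Weyl invariant test function on the real span of the coroots of the real group $G_{v_0}$. Call a pair $(\phi_0,f_0)$ of $K$-finite test functions on $G'_{v_0}$ and $G_{v_0}$ \emph{admissible} if, for every multiplier $\alpha$, there is an associated $K$-finite pair $(\phi_\alpha,f_\alpha)$ with
\[
\tr\widetilde\Pi(\phi_\alpha)=\alpha(\mu(\Pi))\tr\widetilde\Pi(\phi_0),\qquad
\tr\pi(f_\alpha)=\alpha(\mu(\pi))\tr\pi(f_0)
\]
for all $\Pi$ and $\pi$. Let $\overline\Z$ be the ring of algebraic integers.

\begin{proposition}\label{key}
There are numbers $a(\Pi)$ and $b(\pi)$ such that every admissible pair satisfies
\begin{equation}\label{local}
\sum_{\mu(\pi)=\Lambda}b(\pi)\tr\pi(f_0)=\sum_{\mu(\Pi)=\Lambda}a(\Pi)\tr\widetilde\Pi(\phi_0).
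\end{equation}
The sums are finite and run over irreducible unitary representations, $\tau$-stable on the right. Moreover:

(i) if $b(\pi)\ne0$, then $\pi$ occurs in $L^2(\Gamma\backslash G_{v_0})$ for a congruence subgroup $\Gamma$;

(ii) $2^ra(\Pi)\in2\overline\Z$ for $\Pi\ne\Pi_0$, while $2^ra(\Pi_0)\in\zeta+2\overline\Z$ for a root of unity $\zeta$.
\end{proposition}

\begin{proof}
At the compact places and at $S$, take the functions of Lemmas \ref{lefschetz} and \ref{integral}. Consider the irreducible constituents $\Pi$ of the various $I(\xi)$ which have the infinitesimal character of $I(\chi)$, contain $\varrho_v$ for $v\in S$, and are spherical outside $S$. By Harish-Chandra's finiteness theorem they form a finite set $\mathcal P$, and they come from finitely many $(M,\xi)$.

For each $\Pi\in\mathcal P$ which is not close to $\chi$, choose a split place $v\notin S$ and a spherical function which kills $\Pi_v$ and fixes the spherical vector of $I(\chi)_v$. At each finite $v\notin S$, let $\phi_v$ be the convolution of the functions chosen there, or the unit if none was chosen. By (T1) and (T2) it has an associated function $f_v$.

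Proposition \ref{identity} now applies with any associated $K$-finite pair at $v_0$. Collect the terms of \eqref{tf} according to the component at $v_0$, and let $b(\pi)$ and $a(\Pi)$ be the coefficients. At the compact places $f_v$ is constant, so only automorphic representations trivial there contribute to $b(\pi)$. With strong approximation this gives (i).

For (ii), consider a term on the right of \eqref{tf} with $\mu(\Pi_{v_0})=\Lambda$. The product $\prod_{v\ne v_0}\tr\widetilde\Pi_v(\phi_v)$ vanishes unless $\Pi$ lies in $\mathcal P$ and is close to $\chi$. In that case it lies in $\overline\Z$. By Proposition \ref{rigid}, the pairs other than $(\bL,\chi)$ contribute elements of $2^{1-r}\overline\Z$.

The character $\chi$ has multiplicity one in the discrete spectrum of $\bL$. The representation $I(\chi)$ has exactly one irreducible constituent, counted with multiplicity, which contains all the $\varrho_v$ and is spherical outside $S$. This constituent is $\tau$-stable by uniqueness, and its component at $v_0$ is $\Pi_0$. By Proposition \ref{identity} and Lemmas \ref{lefschetz} and \ref{integral}, it contributes $2^{-r}$ times a root of unity. This proves (ii).

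It remains to separate infinitesimal characters, which is done in the usual way. For an admissible pair, let $D(\mu)$ be the difference between the terms with parameter $\mu$ on the two sides of \eqref{tf}. Then $\sum_\mu D(\mu)\alpha(\mu)=0$ for every multiplier $\alpha$. The support of $D$ has bounded real parts, since the representations are unitary and contain one of finitely many $K$-types. By \cite{muller}, the support meets each bounded set in a finite set, and $\sum|D(\mu)|<\infty$.

Choose $\alpha$ with $\alpha(\Lambda)=1$. It decreases rapidly on the support of $D$. Choose an invariant polynomial $P$ with $P(\Lambda)=1$ which vanishes at the finitely many other points of the support where $|\alpha|\ge\frac12$. Using the multipliers $P\alpha^n$ and letting $n\to\infty$, we get $D(\Lambda)=0$. This is \eqref{local}.
\end{proof}

\section{Automorphic representations of complex and real groups}

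\subsection{Proof of Theorem \ref{th1}}\label{pf1}
We first prove Theorem \ref{main} when $v_0$ is complex. Here $\Pi_0=\pi_0\otimes\pi_0$. For $K$-finite $\phi_1,\phi_2$, the pair $(\phi_1\otimes\phi_2,\phi_1*\phi_2)$ is admissible. This follows from (T1) and Arthur's multiplier theorem \cite{arthur83}, applied to $\phi_1$. Letting $\tau$ interchange the factors, we have
\[
\tr\widetilde{\pi\otimes\pi}(\phi_1\otimes\phi_2)=\tr\pi(\phi_1*\phi_2).
\]
By linear independence of characters, \eqref{local} gives $b(\pi_0)=a(\Pi_0)$. A root of unity is not divisible by $2$ in $\overline\Z$, so $a(\Pi_0)\ne0$. By Proposition \ref{key}(i), this proves Theorem \ref{main} for complex $v_0$.

For the lattices in Theorem \ref{th1}, $\sigma$ fixes $\Phi$ pointwise. So every $A_{\Phi'}$ has the form $\pi(Z,1)$, and it occurs for some congruence subgroup. The centre acts trivially on $A_{\Phi'}$, so we may pass from the simply connected group to $G$. Intersect the finitely many resulting lattices with $\Gamma_0$, and let $\Gamma$ be a torsion-free subgroup of finite index in the intersection. Multiplicities do not decrease on passing to such subgroups, which proves (i).

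In \eqref{mats}, the classes of invariant forms are the summand of the trivial representation. So (ii) follows from (i).\qed

\subsection{The case of a real place}\label{real}
We now prove Theorem \ref{main} when $v_0$ is real. Write $G=G_{v_0}$ and $G'=\bG(\C)$, so that $\tau$ is complex conjugation. The base change of the modules $A_{\fr q}(\lambda)$ was studied by Johnson \cite{johnson}. We need it only near the identity and modulo $2$, and we derive this from the tempered case.

Let $\varphi$ be a Langlands parameter for the quasi-split inner form $G^*$ of $G$. It is a discrete parameter for some Levi subgroup. Let $S_\varphi$ be the character of $G$ induced from the sum of the corresponding packet of relative discrete series. If that Levi subgroup does not transfer to $G$, put $S_\varphi=0$. Define $S^*_\varphi$ likewise on $G^*$. Let $I_\varphi$ be the standard representation of $G'$ with parameter $\varphi|_{\C^\times}$. For a suitable extension of each $I_\varphi$ to $G'\rtimes\langle\tau\rangle$ we have:

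\smallskip
(BC) \emph{Test functions $\phi,f$ are associated if and only if $\tr\widetilde I_\varphi(\phi)=S_\varphi(f)$ for all tempered $\varphi$. The equality then holds for all $\varphi$.}
\smallskip

This is a restatement of two theorems, in which stable characters are viewed as functions on $\fr C(\R)$. For tempered $\varphi$, the twisted character of $I_\varphi$ is $\pm S^*_\varphi\circ c'$ by Clozel \cite{clozel82}, and $S_\varphi=\pm S^*_\varphi\circ c$ by Shelstad \cite{shelstad}. (The twisted spaces for $G$ and $G^*$ are identified by a translation. It multiplies norms by a central element, and this affects only the sign.) The Weyl integration formulas then give one implication. Fourier inversion on the Cartan subgroups gives the other, as in \cite[\S5]{shelstad}. The last assertion follows by analytic continuation.

\begin{lemma}\label{allpairs}
The identity \eqref{local} holds for every associated pair $(\phi,f)$, whether or not it is $K$-finite.
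\end{lemma}

\begin{proof}
We use the trace Paley--Wiener theorems of \cite{cd} and, in the twisted case, \cite{delorme,dm}; see \cite[\S1.4]{waldspurger} for a uniform statement. They say that a function on tempered representations is the trace of a $K$-finite test function if it respects the linear relations among characters, is of Paley--Wiener type on each series, and vanishes on all but finitely many series.

On each tempered series $\|\mathrm{Re}\,\mu\|$ is constant, and it is at most $\|\Lambda\|$ for only finitely many series. Let $\alpha$ be a multiplier or the constant $1$. We obtain $K$-finite functions $\phi_\alpha,f_\alpha$ whose tempered traces are those of $\phi,f$ multiplied by $\alpha(\mu)$ if $\|\mathrm{Re}\,\mu\|\le\|\Lambda\|$, and by $0$ otherwise. They are associated, by (BC).

Irreducible characters, twisted or not, are linear combinations of standard ones, and these are analytic continuations of tempered ones. Hence $(\phi_1,f_1)$ is admissible. A standard representation with parameter $\Lambda$ continues a series with $\|\mathrm{Re}\,\mu\|\le\|\Lambda\|$. So $(\phi_1,f_1)$ and $(\phi,f)$ have the same traces in \eqref{local}.
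\end{proof}

Let $\mathcal X$ be the set of $G$-conjugacy classes of pairs $(T,B)$, where $T$ is a maximal torus defined over $\R$ and $B\supset T$ is a Borel subgroup of $G'$. Choosing $T$ stable under the Cartan involution identifies $\mathcal X$ with the set of $K_\C$-orbits on the flag variety. Let $\Lambda_B$ be the $B$-dominant character of $T$ representing $\Lambda$.

For $x=(T,B)$, let $V(x)$ be the standard representation of $G$ attached to $x$ and to the finite dimensional representation with infinitesimal character $\Lambda$; geometrically, it corresponds to the trivial local system on $x$. It is induced from a relative discrete series representation, with parameter $\Lambda_B$, of the centraliser of the split part of $T$. Let $e_x$ be the germ at $1$ of its character. This germ is unchanged if the inducing data are modified on the component group of $T(\R)$.

The $e_x$ are linearly independent. Indeed, by the formula for induced characters, $e_x$ vanishes on every Cartan subgroup which is not conjugate to $T$ and whose split rank is at most that of $T$. On $T$, its numerator is non-zero and involves only the conjugates of $\Lambda_B$ under the real Weyl group. These sets of exponents are disjoint for different $x$ with the same $T$. Put $\mathcal V=\bigoplus_x\Z e_x$.

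Let $Q'$ be a parabolic subgroup of $G'$ opposite to $\tau Q'$. Up to $G$-conjugacy, these are the $\theta$-stable parabolic subgroups. Let $\mathcal X_{Q'}$ be the set of classes of pairs $(T,B)$ with $B\subset Q'$. It is the set of orbits in the closure of a single orbit $x_{Q'}$. If $A_{\fr q'}(\lambda')$ has infinitesimal character $\Lambda$, then Zuckerman's character formula gives
\begin{equation}\label{zuckerman}
A_{\fr q'}(\lambda')=\sum_{x\in\mathcal X_{Q'}}(-1)^{\dim x_{Q'}-\dim x}\,V(x)
\end{equation}
in the Grothendieck group (see \cite[Ch.~9]{vogan} and \cite[\S8]{aj}).

\begin{lemma}\label{form}
There is a linear form $\ell:\mathcal V\to\Z$ which is $1$ on the germ of the character of $\pi_0$, and $0$ on that of every other irreducible unitary representation with infinitesimal character $\Lambda$.
\end{lemma}

\begin{proof}
By Salamanca-Riba's theorem \cite{riba}, every such representation is an $A_{\fr q'}(\lambda')$. By \eqref{zuckerman} it is determined by $x_{Q'}$, and its germ is $e_{x_{Q'}}$ plus an integral combination of $e_x$ with $\dim x<\dim x_{Q'}$. So these germs form part of a basis of $\mathcal V$.
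\end{proof}

\begin{lemma}\label{parity}
For each $\tau$-stable irreducible $\Pi$ with $\mu(\Pi)=\Lambda$ there is a virtual character $\Theta_\Pi$ of $G$, with germ in $\mathcal V$, such that $\tr\widetilde\Pi(\phi)=\Theta_\Pi(f)$ for all associated pairs. It can be chosen so that $\ell(\Theta_{\Pi_0})$ is odd.
\end{lemma}

\begin{proof}
The standard representations $I_w$ of $G'$ with the infinitesimal character of $\Pi_0$ are indexed by the relative positions $w$ of pairs $(B,\tau B')$ of Borel subgroups. Here $I_w$ is the principal series for the character $t\mapsto\Lambda_B(t)\Lambda_{B'}(\tau t)$ of a maximal torus in $B\cap\tau B'$. The action of $\tau$ interchanges $B$ and $B'$. For $x=(T,B)$ in $\mathcal X$, let $w(x)$ be the position of $(B,\tau B)$. It is fixed by $\tau$.

For the quasi-split form $G^*$, every $\tau$-fixed position $w$ arises in this way \cite{rs}. Hence $I_w=I_\varphi$ for some parameter $\varphi$. Two pairs $(T,B)$ have the same position exactly when they differ, up to $G$-conjugacy, by the imaginary Weyl group \cite[\S2]{shelstad}. This is also how the packet of relative discrete series is indexed. Therefore
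\begin{equation}\label{germ}
\text{the germ of }S_\varphi\text{ is }\sum_{w(x)=w}e_x .
\end{equation}

Consider the Grothendieck group of $G'\rtimes\langle\tau\rangle$ at this infinitesimal character. By the Langlands classification it has a basis consisting of the two extensions $I_w^\pm$ for each $\tau$-fixed $w$, and the representations induced from the remaining $I_w$. The latter have twisted character zero. Let $n_w^\pm\in\Z$ be the coefficients of $I_w^\pm$ in the extension of $\Pi$. Then the twisted character of $\Pi$ is $\sum_w(n_w^+-n_w^-)\tr\widetilde I_w^+$. By (BC) and \eqref{germ}, we obtain $\Theta_\Pi$ with germ
\[
\sum_x\pm\big(n^+_{w(x)}-n^-_{w(x)}\big)e_x\in\mathcal V .
\]
Modulo $2$, the coefficient of $e_x$ is $n^+_{w(x)}+n^-_{w(x)}$. This is the coefficient of $I_{w(x)}$ in $\Pi$ as a representation of $G'$.

Now take $\Pi=\Pi_0$ and put $Q=\bQ(\C)$. The trivial representation of $\bL(\C)$ is the alternating sum of the principal series with its infinitesimal character, by Weyl's character formula. Twist this by $\chi_{v_0}$ and induce. We get $\Pi_0=\sum\pm I_w$, where $w$ runs once over the positions of the pairs $(B,\tau B')$ with $B,B'\subset Q$.

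The position $w(T,B)$ is among these exactly when the conjugate $Q'$ of $Q$ containing $B$ is opposite to $\tau Q'$. So the relevant $x$ form the disjoint union of the sets $\mathcal X_{Q'}$, taken over the $G$-classes of such $Q'$. By \eqref{zuckerman}, we have a congruence of germs
\[
\Theta_{\Pi_0}\equiv\sum_{Q'}A_{\fr q'}(\lambda')\pmod{2\mathcal V},
\]
where $\lambda'$ is the conjugate of $\lambda$. The representations on the right are distinct, since the sets $\mathcal X_{Q'}$ are disjoint. One of them is $\pi_0$. Hence $\ell(\Theta_{\Pi_0})$ is odd.
\end{proof}

Every element of $G$ near $1$ is a square $t^2$, and $c(t^2)=c'(t)$. So by (T3), every $f$ supported on regular elements near $1$ is associated with some $\phi$. By Lemmas \ref{allpairs} and \ref{parity}, the germs of $\sum b(\pi)\tr\pi$ and $\sum a(\Pi)\Theta_\Pi$ are equal. Applying $\ell$ and Proposition \ref{key}(ii), we find
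\[
2^rb(\pi_0)=\sum_\Pi2^ra(\Pi)\,\ell(\Theta_\Pi)\in\zeta+2\overline\Z .
\]
Thus $b(\pi_0)\neq0$. This completes the proof of Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{th2}}\label{pf2}
Let $G_1$ be the group of real points of the simply connected algebraic $\R$-group with the same Lie algebra as $G$. It is a product of simple groups, and its cohomological representations are tensor products of cohomological representations of the factors.

For a compact factor, take the trivial lattice. For a non-compact absolutely simple factor, take $F=F_0=\Q(\sqrt2)$, $d=-\sqrt2$, and $\sigma$ a Cartan involution. For a complex factor, take $F_0=\Q(\sqrt2)$, $F=\Q(i\sqrt[4]2)$, $d=1$ and $\sigma=1$. In each non-compact case Theorem \ref{main} applies to all $(Z,\lambda)$. Taking the product of the lattices proves the theorem for $G_1$.

Let $\widetilde G$ be a connected finite cover of both $G$ and $G_1$, and let $\pi$ be a cohomological representation of $G$ with coefficients $V$. The kernel of $\widetilde G\to G_1$ acts trivially on $V$ and on $\bigwedge^*\fr p$, hence on $\pi$. So $\pi$ is also a cohomological representation of $G_1$. It therefore occurs in $L^2(\widetilde\Gamma\backslash\widetilde G)$, where $\widetilde\Gamma$ is the inverse image of a subgroup of finite index in the lattice chosen in $G_1$. Its vectors are invariant under the kernel of $\widetilde G\to G$. Hence $\pi$ occurs for the image of $\widetilde\Gamma$ in $G$.\qed

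\begin{remark}
(i) Let $G$ be a non-compact real or complex simple group of type $G_2$, $F_4$ or $E_8$. Its lattices are arithmetic, by the theorems of Margulis, Corlette, and Gromov and Schoen. Forms of these types over a number field are determined by their real completions \cite[Ch.~6]{pr}. Over a field with only one infinite place, such a form is isotropic if it is non-compact there. So every uniform lattice comes from \S\ref{forms}. By Theorem \ref{main}, \emph{every} uniform lattice in $G$ has a subgroup of finite index for which all cohomological representations with trivial coefficients occur.

(ii) In general, some hypothesis on the rational form is needed in Theorem \ref{main}. For some unitary groups and for triality forms, certain cohomological representations occur for no congruence subgroup \cite{clozel93,bc}. For a lattice of type $3$ attached to an outer involution $\sigma$, Theorem \ref{main} gives the $A_{\Phi'}$ with $\sigma(\Phi')=\Phi'$. We make no claim about the others for these lattices.

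(iii) The proof gives no explicit level, and it does not show that the classes in Theorem \ref{th1} are dual to geometric cycles.
\end{remark}

\end{document}
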